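\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\pt}{\,\mathit{pt}}
\newcommand{\doct}{\delta_{\mathrm{oct}}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\sol}{sol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gma}{gma}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Hales and Ferguson proved the Kepler conjecture by showing that no
decomposition star, the pentahedral prism included, scores more than $8\pt$.
We add a remainder to the resulting volume inequality, and deduce two stronger
forms of the conjecture. First, the face-centered cubic lattice has the least
energy among all configurations of its density, for every sufficiently steep
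repulsive pair potential. This includes $r^{-s}$ for large $s$ and the
Gaussian at low density. Second, the density bound $\pi/\sqrt{18}$ holds for
unequal spheres whose radii are sufficiently close to one another.
\end{abstract}

\title[Soft spheres and unequal spheres]
{The Scoring Bound with a Remainder:\\ Soft Spheres and Unequal Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We identify a \emph{packing} of unit spheres in $\mathbb R^3$ with its set of
centers, called \emph{vertices}. By the theorem of Hales and Ferguson
\cite{Ha98,Ha05,FH,Rev}, no packing has density greater than $\pi/\sqrt{18}$.
Their proof gives each vertex a decomposition star and a score, and bounds the
score by $8\pt$. One star, the pentahedral prism, comes close enough to this
value to need separate treatment, and Ferguson \cite{Fe} proved that it scores
less than $7.9997\pt$. The density bound has since been verified formally
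\cite{Fly}.

For a periodic packing with $N$ vertices in a period of volume $V$, the
scoring bound gives
\[
V-4\sqrt2\,N\ge0.
\]
In Theorem~\ref{thm:score} we replace the zero by a remainder. The remainder
has a fixed positive term for each defect of the packing, such as a
pentahedral prism, and an exact term for each tetrahedron and octahedron away
from the defects. This inequality is strong enough to let us drop either the
assumption that the spheres are hard or the assumption that they are equal.

\subsection{Soft Spheres}
Let
\[
L=\sqrt2\,\{z\in\mathbb Z^3: z_1+z_2+z_3\text{ is even}\}
\]
be the face-centered cubic (fcc) lattice. It has minimal distance $2$ and
covolume $4\sqrt2$.

We call a $C^1$ function $f:(0,\infty)\to(0,\infty)$ \emph{$s$-steep} if
$f'<0$, if $f(r)\to0$ as $r\to\infty$, and if $r^{s+1}|f'(r)|$ is
nonincreasing on $[1,\infty)$. The \emph{energy} $\cE(\omega)$ of a finite set
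$\omega$ is the sum of $f(|v-w|)$ over its unordered pairs. The energy per
point of $L$ is $\cE_L=\frac12\sum_{z\in L\setminus0}f(|z|)$. We write $B_r$
for the closed ball of radius $r$ about the origin.

\begin{thm}\label{thm:energy}
There is an absolute constant $s_0$ with the following property. Let $f$ be
$s_0$-steep, and let $\Lambda\subset\mathbb R^3$ be any locally finite set
with $|\Lambda\cap B_r|/\vol(B_r)\to1/(4\sqrt2)$. Then
\[
\liminf_{r\to\infty}\frac{\cE(\Lambda\cap B_r)}{|\Lambda\cap B_r|}\ge\cE_L.
\]
If $\Lambda$ is periodic, equality holds only when $\Lambda$ is congruent to
$L$.
\end{thm}

The theorem applies to $r^{-s}$ for $s\ge s_0$, and to $e^{-ar^2}$ and
$e^{-ar}/r$ for $a\ge s_0$. By scaling, it covers the first potential at every
density and the other two at every sufficiently low density.

Hardin and Saff \cite{HS} showed that for $s>3$, the least value of
$\sum_{i\ne j}|x_i-x_j|^{-s}$ over $n$ points of the unit cube is asymptotic
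to $C_{s,3}\,n^{1+s/3}$, for some constant $C_{s,3}$.

\begin{cor}\label{cor:riesz}
For $s\ge s_0$, we have
$C_{s,3}=(4\sqrt2)^{s/3}\sum_{z\in L\setminus0}|z|^{-s}$.
\end{cor}

\subsection{Unequal Spheres}

\begin{thm}\label{thm:unequal}
There is an absolute constant $\epsilon_0>0$ such that non-overlapping spheres
with radii in $[1,1+\epsilon_0]$ fill at most the fraction $\pi/\sqrt{18}$ of
any cube containing them. Hence every packing of space by such spheres has
upper density at most $\pi/\sqrt{18}$. A periodic one attains this density
only if it is a close packing of equal spheres.
\end{thm}

Each of the two theorems contains the Kepler conjecture. For the second this
is clear. For the first, dilate a periodic packing denser than $L$ to the
density of $L$. Its minimal distance then exceeds $2$, so for large $s$ its
$r^{-s}$ energy would be less than that of $L$.

\begin{remark}
We use the computer-assisted Hales--Ferguson theorem, including its equality
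case, and we make no new computer calculations. We do not lower the number
$7.9997$; what we strengthen is the inequality for which that bound was proved.
The constants $s_0$ and $\epsilon_0$ come from a compactness argument, and we
have no numerical values for them.
\end{remark}

\subsection{Earlier Work}
Among lattices, fcc minimizes the $r^{-s}$ energy for large $s$, by Ryshkov
\cite{Ry}. Luo and Wei have announced this for all $s>3$; see \cite{Qiu} for
an account and for smaller exponents. Among all configurations, the Kepler
conjecture determines the limit of $C_{s,3}^{1/s}$ as $s\to\infty$ \cite{BHS},
but not any single $C_{s,3}$. The corresponding energy problems are solved in
dimensions $8$ and $24$ \cite{CKMRV}, and a solution in the plane has been
announced \cite{OAI}.

In dimension three, S\"ut\H o \cite{Su} found pair potentials with highly
degenerate periodic ground states. The result closest to
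Theorem~\ref{thm:energy} is that of Flatley and Theil \cite{FT}, which builds
on Theil's planar theorem \cite{Th}. They prove fcc crystallization for a pair
potential with a well, together with a three-body term which forces the local
geometry. In our setting the score forces the local geometry, and no three-body
term is needed. We take from \cite{Th,FT} the plan of comparing all errors
with the number of defects and the sum of squared strains, of mapping
defect-free regions to the lattice, and of selecting fcc by third neighbors.

Scores of Hales's type have been used to put a price on defects in hard-core
lattice gases \cite{MSS,He}. The planar analogue of Theorem~\ref{thm:unequal}
is due to Blind \cite{Bl} and G.~Fejes T\'oth \cite{GFT}. Our correction term
for unequal radii is modeled on the solid angle curvature of Cooper and Rivin
\cite{CR}. To our knowledge, Theorems~\ref{thm:energy} and \ref{thm:unequal}
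are both new.

\subsection{The Score}
For a convex polyhedron $C$ with a vertex $v$, let $\sol(C,v)$ be the solid
angle at $v$. Set
\begin{gather*}
\doct=\frac{\pi-4\arctan(\sqrt2/5)}{\sqrt8},\qquad
\pt=4\arctan(\sqrt2/5)-\frac\pi3,\\
\gma(C)=-\doct\vol(C)+\frac13\sum_v\sol(C,v).
\end{gather*}
Then $\gma$ is $1\pt$ on the regular tetrahedron of edge $2$ and $0$ on the
regular octahedron of edge $2$. Also $16\pi/3-8\pt=16\sqrt2\,\doct$.

We recall what we need of the construction in \cite{FH,Fe}. Take a
\emph{saturated} packing, one with no room for another sphere. An \emph{edge}
is a pair of vertices at distance at most $2.51$. A \emph{quasi-regular
tetrahedron} has four vertices joined by six edges. A \emph{quarter} has five
edges and a diagonal of length between $2.51$ and $\sqrt8$. The
\emph{$Q$-system} is a non-overlapping family consisting of all quasi-regular
tetrahedra and some quarters. If it contains one quarter along a diagonal, it
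contains them all.

The rest of space is divided into \emph{$V$-cells}. A point $x$ goes to the
$V$-cell of its nearest vertex $w$, unless it lies in a \emph{tip} at $w$. For
that to happen, some simplex of the $Q$-system must have $w$ as a vertex, and
the plane of the opposite face must separate $w$ from both $x$ and the
circumcenter.

The \emph{decomposition star} at $v$ consists of the $V$-cell and the
simplices of the $Q$-system at $v$. It lies within a bounded distance of $v$.
The edges between neighbors of $v$ cut the space about $v$ into cones, and
these cut the star into \emph{standard clusters}. The score $\sigma(v)$ is the
sum of the scores of the clusters. We quote four facts, with the numbering of
the arXiv versions.

\begin{enumerate}
\item[(H1)] \cite[\S3, (3.9)--(3.12)]{FH}. A quasi-regular tetrahedron $S$ of
circumradius less than $1.41$ scores $\gma(S)$. A cluster over a quadrilateral
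scores the sum of the scores of its quarters, plus
$4(-\doct\vol(\Omega')+\sol(\Omega')/3)$, where $\Omega'$ is the part of the
$V$-cell in its cone. The scores of a quarter $Q$ at its four vertices add up
to $4\gma(Q)$.

\item[(H2)] \cite[Lemma 3.13]{FH}. A quasi-regular tetrahedron scores at most
$1\pt$. A cluster over a quadrilateral scores at most $0$.

\item[(H3)] \cite[proof of Proposition 3.14]{FH}. For a saturated packing
$\Lambda$,
\[
\sum_{v\in\Lambda\cap B_r}\sigma(v)
=-4\doct\vol(B_r)+\frac{16\pi}3|\Lambda\cap B_r|+O(r^2).
\]

\item[(H4)] \cite[Theorems 1.6 and 1.7]{Ha98}, \cite{Ha05}. The decomposition
stars, regarded as finite clusters of vertices with combinatorial markings,
form a compact space on which $\sigma$ is continuous. The maximum of $\sigma$
is $8\pt$. At a maximum, the neighbors of the center form the twelve-point
kissing pattern of the fcc or the hexagonal close (hcp) packing.
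\end{enumerate}

Ferguson's theorem is the case of (H4) in which the star is a pentahedral
prism.

\subsection{Conventions}
A \emph{periodic set} is a union of $N\ge1$ cosets of a lattice of covolume
$V$. Sums and cardinalities attached to a periodic set are taken per period,
that is, over orbits of this lattice. The letters $K$ and $c$ denote large and
small positive absolute constants, which may change from line to line. From now
on, the constants in $O(\cdot)$ are absolute, except in boundary terms
$O(r^2)$.

\section{Crystalline Vertices}

\subsection{Close Packings}
A \emph{close packing} is a stack of hexagonal layers of unit spheres, each
resting in the hollows of the one below. The following properties are standard;
see \cite[Chapter 1]{DSP}.

A close packing tiles space by regular tetrahedra and octahedra of edge $2$.
Each vertex lies in eight tetrahedra and six octahedra, and each edge lies in
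two of each. The twelve neighbors of a vertex form the fcc or the hcp pattern.
The next six vertices are the opposite corners of its octahedra, at distance
$\sqrt8$, and all others are at distance at least $\sqrt{32/3}$. The Voronoi
cell of a vertex is the convex hull of the centers of its fourteen tiles, and
lies in the interior of their union.

Conversely, a nonempty packing in which every vertex is surrounded by one of
the two patterns is a close packing \cite[\S1.3]{DSP}. If only the fcc pattern
occurs, it is congruent to $L$.

\subsection{Cells}
In any packing, a \emph{cell} is the convex hull of a set of vertices whose
edges form exactly the graph of a tetrahedron or an octahedron. The cells of a
close packing are its tiles.

Fix $r_0\ge20$ such that every decomposition star lies within $r_0/2$ of its
center. We say that a vertex $v$ of $\Lambda$ is \emph{$\eta$-crystalline} if
there is a close packing $P$ such that, within distance $r_0$ of $v$, every
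point of either set lies within $\eta$ of the other set.

We always take $\eta$ smaller than a suitable absolute constant. Close packings
have only finitely many pieces of a given radius, up to congruence. So by
continuity the following holds at every vertex $w$ within $r_0/2+2$ of an
$\eta$-crystalline vertex. The edges and cells at $w$ correspond to those of
$P$, and distinct cells do not overlap. The Voronoi cell $\Omega(w)$ lies in
the interior of the union of the fourteen cells at $w$, and within
$\sqrt2+O(\eta)$ of $w$.

We say that $v$ is \emph{$\theta$-regular} if each point of some fcc or hcp
pattern centered at $v$ lies within $\theta$ of a vertex.

\begin{lem}\label{lem:compact}
\textup{(a)} For each $\theta>0$ there is $\kappa_1>0$ such that every vertex
of a saturated packing which is not $\theta$-regular has
$\sigma(v)\le8\pt-\kappa_1$.

\textup{(b)} For each $\eta$ there are $\theta>0$ and $r_1>r_0+1$ such that a
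vertex is $\eta$-crystalline whenever all vertices within $r_1$ of it are
$\theta$-regular.
\end{lem}

\begin{proof}
If (a) fails, there is a sequence of stars, none of them $\theta$-regular,
with scores tending to $8\pt$. By (H4), a subsequence converges to a star
which contains one of the two patterns. This is a contradiction.

If (b) fails, there are packings $\Lambda_n\ni0$ in which all vertices of
$B_n$ are $(1/n)$-regular, but $0$ is not $\eta$-crystalline. A subsequence
converges on bounded sets to a packing in which every vertex is surrounded by
one of the patterns. The limit is a close packing, and this is again a
contradiction.
\end{proof}

For a cell $C$, let $C_0$ be the regular cell of the same type with edge $2$,
and let $|C|$ be the number of its vertices. Write the length of an edge $e$ as
$2+x_e$. Set
\begin{gather*}
\Delta(C)=\sum_{v}\bigl(\sol(C,v)-\sol(C_0)\bigr),\\
X(C)=\vol(C)-\vol(C_0)-\frac{\Delta(C)}{3\doct}.
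\end{gather*}
Let $\alpha_C=1/6$ for a tetrahedron and $\alpha_C=1/3$ for an octahedron.

\begin{lem}\label{lem:expand}
A cell $C$ close to $C_0$ is within $O(|x|)$ of a congruent copy of $C_0$, and
\[
\vol(C)-\vol(C_0)=\sqrt2\,\alpha_C\sum_ex_e+O(|x|^2),\qquad
\Delta(C)=O(|x|^2).
\]
For an octahedron, the lengths $d_i$ of the three diagonals satisfy
\[
\sum_i(d_i-\sqrt8)=\frac{\sqrt2}4\sum_ex_e+O(|x|^2).
\]
\end{lem}

\begin{proof}
Convex simplicial polyhedra are infinitesimally rigid \cite{De}, and $C$ has
$3|C|-6$ edges. So the $x_e$ are analytic coordinates on the congruence classes
near $C_0$. The three functions in the lemma are invariant under the symmetries
of $C_0$, which are transitive on edges. The differential of each is therefore
a multiple of $\sum x_e$. We find the multiple by dilating $C_0$, whose volume
is $2\sqrt2/3$ or $8\sqrt2/3$.
\end{proof}

\section{The Scoring Bound}

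At a crystalline vertex $v$, the cones of the standard clusters are the cones
of the fourteen cells. We write $\sigma(C,v)$ for the score of the cluster
belonging to $C$. The next lemma shows that the scoring rules move nothing from
one cell to another.

\begin{lem}\label{lem:cell}
Let $C$ be a cell of a saturated packing, all of whose vertices are
$\eta$-crystalline. Then $\sum_v\sigma(C,v)=4\gma(C)$, where $v$ runs over the
vertices of $C$.
\end{lem}

\begin{proof}
A tetrahedral cell has circumradius close to $\sqrt{3/2}<1.41$, and (H1)
applies. So let $C$ be an octahedron, and let $v$ be one of its vertices.

By the list of distances in a close packing, a simplex of the $Q$-system near
$v$ is either a tetrahedral cell or a quarter of an octahedral cell. Hence each
cell near $v$ either is a union of simplices of the $Q$-system or overlaps
none of them.

Let $x$ be a point outside the $Q$-system within $r_0/2$ of $v$, and let $w$ be
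its nearest vertex. Suppose that $x$ lies in a tip at $w$, coming from a
simplex $S$. A nearly regular tetrahedron contains its circumcenter, so $S$ is
a quarter of an octahedral cell $C'$. The circumcenter of $S$ is near the
center of $C'$. It is therefore on the inner side of the two nearly equilateral
faces of $S$, and the face opposite $w$ must contain the diagonal. The plane of
this face has distance $\sqrt2+O(\eta)$ from $w$, and its point nearest to $w$
is within $O(\eta)$ of the center of $C'$. Now $x$ lies beyond this plane, and
$|x-w|\le\sqrt2+O(\eta)$. So $x$ is within $O(\sqrt\eta)$ of the center of
$C'$. But $C'$ is filled by the $Q$-system, which is a contradiction.

Thus the $V$-cell at $v$ is $\Omega(v)$ with the $Q$-system removed. Moreover
$\Omega(v)$ meets the cone of $C$ in $\Omega(v)\cap C$.

If $C$ is filled by four quarters $Q$, the $V$-cells contribute nothing, and
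by (H1) the scores add up to $\sum_Q4\gma(Q)=4\gma(C)$. Otherwise
\[
\sigma(C,v)=4\bigl(-\doct\vol(\Omega(v)\cap C)+\sol(C,v)/3\bigr).
\]
The six sets $\Omega(v)\cap C$ partition $C$, since the Voronoi cell of any
other vertex lies in the cells at that vertex. The sum is again $4\gma(C)$.
\end{proof}

\begin{remark}
The journal versions of \cite{FH,Ha05} describe $V$-cells differently. There a
point goes to the nearest vertex which is not screened from it by a triangle of
edges or by a face of the $Q$-system. The lemma is unaffected. The point $x$
and its nearest vertex lie in a common octahedral cell, and no such triangle or
face enters that cell.
\end{remark}

We can now state the scoring bound with its remainder.

\begin{thm}\label{thm:score}
For each sufficiently small $\eta>0$ there is $\kappa>0$ with the following
property. Every periodic packing $\Lambda$ has a subset $\cD$ of
\emph{defects}, with the same periods, such that all other vertices are
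$\eta$-crystalline and
\begin{equation}\label{eq:score}
V-4\sqrt2\,N\ \ge\ \kappa|\cD|+\sum_{C\ \mathrm{sound}}X(C).
\end{equation}
Here a cell is \emph{sound} if none of its vertices is a defect. Each term
$X(C)$ is nonnegative.
\end{thm}

\begin{proof}
Add cosets of the period lattice to $\Lambda$ until it becomes a saturated
packing $\hat\Lambda$. Take $\theta$, $r_1$ and $\kappa_1$ from
Lemma~\ref{lem:compact}. Let $H$ consist of the added vertices and the vertices
of $\hat\Lambda$ which are not $\theta$-regular. Let $\cD$ be the set of
vertices of $\Lambda$ within $r_1$ of $H$. Then $|\cD|\le(r_1+1)^3|H|$, and
every vertex of $\Lambda\setminus\cD$ is $\eta$-crystalline in both packings.

For $v\in\hat\Lambda$, set $E(v)=(8\pt-\sigma(v))/(4\doct)$, and increase this
by $4\sqrt2$ if $v$ is an added vertex. By (H3),
\begin{equation}\label{eq:sumE}
\sum_{v\in\hat\Lambda\cap B_r}E(v)
=\vol(B_r)-4\sqrt2\,|\Lambda\cap B_r|+O(r^2).
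\end{equation}
By (H4), we have $E\ge0$ everywhere. On $H$ we have
$E\ge\kappa_2:=\min(\kappa_1/(4\doct),4\sqrt2)$.

A vertex $v\in\Lambda\setminus\cD$ lies in eight tetrahedra and six octahedra.
So $E(v)$ is the sum over these cells of
\[
E(C,v)=\frac{\gma(C_0)-\sigma(C,v)}{4\doct}.
\]
Each of these terms is nonnegative by (H2), so we may discard those in which
$C$ is not sound. If $C$ is sound, Lemma~\ref{lem:cell} gives
\[
\sum_vE(C,v)=\frac{\gma(C_0)-\gma(C)}{\doct}=X(C).
\]
Here we use that a tetrahedron has four vertices, and that $\gma(C_0)=0$ for
an octahedron.

The sets $H$ and $\Lambda\setminus\cD$ are disjoint, so both lower bounds may
be used in \eqref{eq:sumE}. Divide by $\vol(B_r)/V$ and let $r\to\infty$. We
obtain \eqref{eq:score} with $\kappa=\kappa_2/(r_1+1)^3$.
\end{proof}

\begin{remark}
The coefficient of $X(C)$ in \eqref{eq:score} is exactly $1$, and equality
holds for a slightly dilated close packing. Both applications depend on this,
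because in each of them $X(C)$ must cancel another term to first order.
\end{remark}

We record some bookkeeping. Call a vertex \emph{interior} if it is not a
defect and its fourteen cells are sound. All but $K|\cD|$ vertices are
interior. At an interior vertex $v$,
\begin{equation}\label{eq:vertex}
\sum_{C\ni v}\frac{\vol(C_0)}{|C|}=4\sqrt2,\qquad
\sum_{C\ni v}\bigl(\sol(C,v)-\sol(C_0)\bigr)=0.
\end{equation}
A \emph{sound edge} is an edge of a sound cell. The weights $\alpha_C$ of the
sound cells containing it add up to a number in $[1/6,1]$. If one of its ends
is interior, it lies in two sound cells of each type, and this number is $1$.

\section{The Density Bound}

We deduce Theorem~\ref{thm:unequal} from a relation on single cells, which is
established in Section~\ref{sec:comp}.

Suppose that the vertices of a cell $C$ carry radii $r_v=1+t_v$. The
\emph{gap} on an edge $e=\{u,v\}$ is $g_e=x_e-t_u-t_v$. For a constant $\mu$,
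set
\[
Y(C)=X(C)-\frac{\vol(C_0)}{|C|}\sum_v(r_v^3-1)
-\mu\sum_vt_v\bigl(\sol(C,v)-\sol(C_0)\bigr).
\]
The last term is a correction which will cancel at each interior vertex.

\begin{lem}\label{lem:unequal}
There are absolute constants $\mu,\eta_1>0$ such that $Y(C)\ge0$ whenever $C$
is close to $C_0$ and all $t_v$ and $g_e$ lie in $[0,2\eta_1]$. Equality holds
only if all gaps vanish and all radii are equal.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:unequal}]
Repeating the cube periodically, we reduce to a periodic arrangement. Its
centers form a packing of unit spheres. Apply Theorem~\ref{thm:score} with a
fixed $\eta\le\eta_1$, and take $\epsilon_0\le\eta$. Then
Lemma~\ref{lem:unequal} applies to every sound cell.

Sum $Y(C)$ over the sound cells, and collect the terms in $r_v$ and $t_v$ by
vertices. By \eqref{eq:vertex}, an interior vertex contributes
$-4\sqrt2(r_v^3-1)$. The contribution of any other vertex differs from this by
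$O(\epsilon_0)$. Hence \eqref{eq:score} gives
\[
V-4\sqrt2\sum_vr_v^3\ \ge\ (\kappa-K\epsilon_0)|\cD|
+\sum_{C\ \mathrm{sound}}Y(C).
\]
Choose $\epsilon_0<\kappa/K$. The right side is nonnegative, so the density
$\frac{4\pi}3\sum r_v^3/V$ is at most $\pi/\sqrt{18}$.

If equality holds, there are no defects and every $Y(C)$ vanishes. On a
connected component of the graph of edges, the radii then have a common value
$r$, and all cells are regular of edge $2r$. So this component is a dilated
close packing, and it leaves no room for any other sphere.
\end{proof}

\section{The Energy Bound}

Let $f$ be $s$-steep, with $s$ large. Put $F=-f'$, and multiply $f$ by a
constant so that $F(2)=1$. Steepness says that
\begin{equation}\label{eq:steep}
F(r')\le F(r)\,(r/r')^{s+1}\qquad(1\le r\le r').
\end{equation}
In particular $f$ is convex on $[1,\infty)$, and $f(r)\le rF(r)/s$ there. We
write $o(1)$ for a quantity which tends to $0$ as $s\to\infty$, uniformly in
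$f$ and in the configuration.

Define the pressure $p$ and the constant $h$ by
\[
\sqrt2\,p=\frac1{24}\sum_{z\in L\setminus0}|z|F(|z|)=1+o(1),\qquad
h=\cE_L+4\sqrt2\,p=4+o(1).
\]
For a periodic set $\Lambda$, let
$\cE(\Lambda)=\frac12\sum_v\sum_{w\ne v}f(|v-w|)$, where $v$ runs over one
period and $w$ runs over all of $\Lambda$. Set
\[
\Phi(\Lambda)=\cE(\Lambda)-hN+pV=\cE(\Lambda)-N\cE_L+p\,(V-4\sqrt2\,N).
\]

\begin{thm}\label{thm:phi}
If $s$ is larger than an absolute constant, then $\Phi(\Lambda)\ge0$ for every
periodic set $\Lambda$. Equality holds only if $\Lambda$ is congruent to $L$.
\end{thm}

We will choose constants in this order: first $\eta$, which determines
$\kappa$; then $\epsilon\le\eta$; and finally $s$.

\subsection{Reduction to a Packing}
By \eqref{eq:steep},
\[
f(2-\epsilon)\ge\int_{2-\epsilon}^2(2/r)^{s+1}\,dr>2h
\]
for large $s$. So if a point lies at distance less than $2-\epsilon$ from
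another, deleting its coset strictly lowers $\Phi$. If all cosets are deleted,
the value left is $pV>0$. We may therefore assume that all distances in
$\Lambda$ are at least $2-\epsilon$.

Let $\lambda=2/(2-\epsilon)$, and apply Theorem~\ref{thm:score} to the packing
$\lambda\Lambda$. We carry its edges, cells and defects back to $\Lambda$, and
measure all lengths and volumes in $\Lambda$. Then $|x_e|\le2\eta$ on every
sound edge. Set
\[
T=\sum_{C\ \mathrm{sound}}\alpha_C\sum_{e\subset C}x_e,\qquad
\xi=\sum_{e\ \mathrm{sound}}x_e^2.
\]

In the next three sums, $C$ runs over the sound cells. By \eqref{eq:vertex},
the number $M_0=4\sqrt2\,N-\sum\vol(C_0)$ lies between $0$ and $K|\cD|$. Solid
angles are unchanged by dilation, so \eqref{eq:score} reads
\[
\lambda^3\Bigl(V-\sum\vol(C)\Bigr)\ge M_0+\kappa|\cD|
-\sum\frac{\Delta(C)}{3\doct}.
\]
Divide by $\lambda^3$ and apply Lemma~\ref{lem:expand}. We find
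\[
V-4\sqrt2\,N\ge\lambda^{-3}\kappa|\cD|-(1-\lambda^{-3})M_0+\sqrt2\,T-K\xi.
\]
If $\epsilon$ is small enough compared with $\kappa$, this gives
\begin{equation}\label{eq:volume}
V-4\sqrt2\,N\ \ge\ \frac\kappa2|\cD|+\sqrt2\,T-K\xi.
\end{equation}

\subsection{Shells}
The nonzero vectors of $L$ fall into \emph{shells} of radii
$R=2,\sqrt8,\sqrt{12},\dots$, with $R^2\in4\mathbb Z$. Let $n_R$ be the size of
a shell. List the nonzero vectors of $L$ by increasing length, and let $J_R$ be
the set of positions occupied by the shell of radius $R$. Thus
$J_2=\{1,\dots,12\}$, $J_{\sqrt8}=\{13,\dots,18\}$, and $J_{\sqrt{12}}$ begins
with $19$.

For $v\in\Lambda$, let $\rho_1(v)\le\rho_2(v)\le\cdots$ be the distances to the
other points. Define
\[
W_R=\frac12\sum_v\sum_{j\in J_R}f(\rho_j(v)),\qquad
D_R=W_R-\frac{n_R}2Nf(R)+\frac{n_RRF(R)}{24}\,T.
\]
By the definition of $p$,
\begin{equation}\label{eq:shellsum}
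\sum_RD_R=\cE(\Lambda)-N\cE_L+\sqrt2\,pT.
\end{equation}

An interior vertex is \emph{cubic} if its neighbors approximate the fcc
pattern. Let $\cH$ be the set of the remaining interior vertices, whose
neighbors approximate the hcp pattern. In Section~\ref{sec:comp} we establish
the following relations.

\begin{lem}\label{lem:shells}
Suppose that $s\ge2/\eta$. Then
\begin{enumerate}
\item[(a)] $D_2\ge\xi/(36\eta)-o(1)|\cD|$;
\item[(b)] $D_{\sqrt8}\ge-o(1)(|\cD|+\xi)$;
\item[(c)] $D_R\ge-KR^{13}F(R)\,(|\cD|+|\cH|+\xi)$ for $R\ge\sqrt{12}$. When
$R=\sqrt{12}$, we may add $cF(3.4)|\cH|$ to the right side.
\end{enumerate}
\end{lem}

\subsection{Summing the Relations}

\begin{proof}[Proof of Theorem~\ref{thm:phi}]
Add $p$ times \eqref{eq:volume} to \eqref{eq:shellsum}. The terms in $T$
cancel, leaving
\[
\Phi(\Lambda)\ge\sum_RD_R+\frac{p\kappa}2|\cD|-K\xi.
\]
Since $\sqrt{12}>3.4$, inequality \eqref{eq:steep} gives
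$\sum_{R\ge\sqrt{12}}R^{13}F(R)=o(1)F(3.4)$. Also $F(3.4)\le1$. So by
Lemma~\ref{lem:shells},
\[
\Phi(\Lambda)\ge\Bigl(\frac{p\kappa}2-o(1)\Bigr)|\cD|
+\Bigl(\frac1{36\eta}-K-o(1)\Bigr)\xi+\bigl(c-o(1)\bigr)F(3.4)|\cH|.
\]
Fix $\eta$ so that $1/(36\eta)>K+1$, and then fix $\epsilon$ as above. For
large $s$, all three coefficients are positive.

If $\Phi(\Lambda)=0$, then no coset was deleted, $\cD$ and $\cH$ are empty, and
$\xi=0$. Every cell is then regular of edge $2$, and every vertex is surrounded
by the fcc pattern. So $\Lambda$ is congruent to $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy} and Corollary~\ref{cor:riesz}]
For a periodic set of the given density, $V=4\sqrt2\,N$, and the energy per
point tends to $\cE(\Lambda)/N$. This case, with its statement of equality, is
Theorem~\ref{thm:phi}.

Next let $\omega$ be a finite subset of a cube of side $\ell\ge1$. We claim
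that
\begin{equation}\label{eq:cube}
\cE(\omega)\ge h|\omega|-p\ell^3-K\ell^2.
\end{equation}
Deleting points as before, we may assume that all distances are at least
$2-\epsilon$. Repeat $\omega$ with period $\ell+2$ in the three coordinate
directions. Since $f(r)\le Kr^{-5}$ for $r\ge2$, a point at depth $t$ in the
cube has energy at most $K(t+2)^{-2}$ with the other copies. So the copies add
at most $K\ell^2$ per period, and Theorem~\ref{thm:phi} gives \eqref{eq:cube}.

Now cover $B_r$ by cubes of a grid of side $\ell$. Apply \eqref{eq:cube} to
the part of $\Lambda\cap B_r$ in each cube, and discard the positive
interactions between different cubes. As $r\to\infty$, the lower limit of the
energy per point is at least $h-4\sqrt2(p+K/\ell)$. This tends to $\cE_L$ as
$\ell\to\infty$.

For the corollary, apply \eqref{eq:cube} to $n$ points with
$\ell^3=4\sqrt2\,n$, and rescale to the unit cube. This gives the lower bound
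on $C_{s,3}$. Cubical pieces of $L$ give the upper bound.
\end{proof}

\section{Computations}\label{sec:comp}

It remains to prove Lemmas~\ref{lem:unequal} and \ref{lem:shells}. We take the
cases in turn.

\subsection{Cells with Unequal Radii}
We prove Lemma~\ref{lem:unequal}. Regard $Y$ as an analytic function of
$(t,g)$, and begin with the case $g=0$.

Write $r_v=\bar r(1+\tau_v)$ with $\sum\tau_v=0$. Then $C$ is the dilate by
$\bar r$ of the cell $C_\tau$ with $x_{uv}=\tau_u+\tau_v$. All vertices have
the same degree, so these numbers add up to zero. By Lemma~\ref{lem:expand},
\begin{multline}\label{eq:tau}
X(C)-\frac{\vol(C_0)}{|C|}\sum_v(r_v^3-1)\\
=\bar r^3\Bigl(\vol(C_\tau)-\frac{\vol(C_0)}{|C|}\sum_v(1+\tau_v)^3\Bigr)
-\frac{\Delta(C_\tau)}{3\doct}\ \ge\ -K|\tau|^2.
\end{multline}

Let $\mathcal J$ be the differential at $\tau=0$ of the map
$\tau\mapsto(\sol(C_\tau,v))_v$. It commutes with the symmetries of $C_0$. For
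a tetrahedron, the space $\sum\tau_v=0$ is an absolutely irreducible
representation. For an octahedron, it is the orthogonal sum of two inequivalent
ones, consisting of the functions which are odd and even under the antipodal
map. So $\mathcal J$ acts on each of these three spaces by a scalar.

To find the signs of the scalars, fix a vertex $v$ and use the following
vectors. On the tetrahedron, take $3$ at $v$ and $-1$ elsewhere. For the odd
functions, take $1$ at $v$, $-1$ at its antipode, and $0$ elsewhere. For the
even functions, take $2$ at $v$ and its antipode, and $-1$ elsewhere. Along
each of these directions, $v$ remains the apex of a regular pyramid over its
neighbors. The ratio of its lateral edge to its base edge has positive
derivative, so the solid angle at $v$ has negative derivative. Hence all three
scalars are negative, and $\langle\tau,\mathcal J\tau\rangle\le-c|\tau|^2$.

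Since $t_v=(\bar r-1)+\bar r\tau_v$, it follows that
\[
\sum_vt_v\bigl(\sol(C,v)-\sol(C_0)\bigr)
=(\bar r-1)\Delta(C_\tau)+\bar r\langle\tau,\mathcal J\tau\rangle+O(|\tau|^3)
\le-\frac c2|\tau|^2,
\]
provided that $\eta_1$ is small. Comparing with \eqref{eq:tau}, we can fix
$\mu$ so large that $Y(t,0)\ge|\tau|^2$.

Finally, $\partial Y/\partial g_e=\sqrt2\,\alpha_C$ at $(t,g)=0$, by
Lemma~\ref{lem:expand}. After decreasing $\eta_1$, these derivatives are at
least $\alpha_C$ throughout the domain. Therefore
\[
Y(t,g)\ge|\tau|^2+\alpha_C\sum_eg_e,
\]
which proves the lemma.\qed

\subsection{The First Shell}
We prove Lemma~\ref{lem:shells}(a). For $0\le y\le2\eta$, inequality
\eqref{eq:steep} gives
\[
1-F(2+y)\ge1-\frac1{1+sy/2}\ge\frac y{3\eta},\qquad
F(2-y)-1\ge\frac{sy}2\ge\frac y\eta.
\]
Integrating, we find
\[
f(2+x)\ge f(2)-x+\frac{x^2}{6\eta}\qquad(|x|\le2\eta).
\]

A sound edge joins each of its ends to one of the twelve nearest points. Its
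total weight lies in $[1/6,1]$, and the weights of all sound edges add up to at
least $6N-K|\cD|$. Therefore
\[
W_2\ge\sum_{C\ \mathrm{sound}}\alpha_C\sum_{e\subset C}f(2+x_e)
\ge(6N-K|\cD|)f(2)-T+\frac\xi{36\eta}.
\]
Since $n_2=12$ and $f(2)=o(1)$, this is (a).\qed

\subsection{The Second Shell}
We prove (b). There are $N+O(|\cD|)$ sound octahedra, and their diagonals are
all distinct. A diagonal joins each of its ends to a point whose position is in
$J_{\sqrt8}$. The sum of $x_e$ over the edges of all sound octahedra, counted
with multiplicity, is $2T+O(|\cD|)$. By convexity of $f$ and
Lemma~\ref{lem:expand},
\[
W_{\sqrt8}\ge3(N-K|\cD|)f(\sqrt8)
-F(\sqrt8)\Bigl(\frac{\sqrt2}2T+K|\cD|+K\xi\Bigr).
\]
Since $n_{\sqrt8}=6$, and $f(\sqrt8)$ and $F(\sqrt8)$ are $o(1)$, this is
(b).\qed

\subsection{The Distant Shells}
We prove (c). Fix a shell $Z$ of radius $R\ge\sqrt{12}$. We will compare
distances of size $R$ with edge lengths, by means of local maps from $L$ to
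$\Lambda$.

Let $G$ be the group of the $48$ signed permutations of the coordinates. Let
$U$ consist of $0$ and the twelve minimal vectors of $L$. We use the following
decomposition. A vector of $L$ has an even coordinate, so after a permutation
it is $z=\sqrt2(z_1,z_2,z_3)$ with $z_3$ and $z_1+z_2$ even. Then
\begin{equation}\label{eq:decomp}
\frac z{\sqrt2}=\frac{z_1+z_2}2(1,1,0)+\frac{z_1-z_2}2(1,-1,0)
+\frac{z_3}2(0,1,1)+\frac{z_3}2(0,-1,1).
\end{equation}
We abbreviate this as $z=\sum_{i=1}^4m_ib_i$, where the $b_i$ are minimal
vectors and the $m_i$ are integers. Note that $\sum m_i^2=|z|^2/4$, and hence
$\sum|m_i|\le|z|$.

\subsubsection{Flat vertices}
Set $\nu=c_1/R$ and $\beta=c_2/R^3$. Here $c_1$ is a small absolute constant,
and $c_2$ is an absolute constant which is small compared with $c_1$.

Call $v$ \emph{flat} if every vertex within $6R$ of $v$ is cubic, and all edges
of the cells at those vertices have $|x_e|\le\beta$. Let $M$ be the number of
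vertices which are not flat. At most $K|\cD|+|\cH|$ vertices are not cubic, and
at most $\xi/\beta^2$ sound edges have $|x_e|>\beta$. Therefore
\begin{equation}\label{eq:M}
|\cD|\le M\le KR^9\,(|\cD|+|\cH|+\xi).
\end{equation}

\subsubsection{Charts}
A \emph{frame} at a cubic vertex is a graph isomorphism from $U$ onto that
vertex and its neighbors. There are $48$ frames at each cubic vertex, because
$G$ is the automorphism group of the graph of the cuboctahedron.

A \emph{chart} at a flat vertex $v$ is a map $y:L\cap B_{2R}\to\Lambda$ with
$y(0)=v$, which differs from some isometry by at most $\nu$ at every point. Its
restriction to $U$ is a frame.

We will use a uniqueness principle. Suppose that two maps into $\Lambda$ are
defined on subsets of $L\cap B_{2R}$, that each is within $\nu$ of an isometry,
and that they agree on $a+U$ for some $|a|\le R$. The difference of the two
isometries is affine, and is at most $2\nu$ on $a+U$. So it is at most $K\nu R$
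on $B_{2R}$. For small $c_1$ the two maps differ by less than $1$, and hence
they agree wherever both are defined.

\begin{lem}\label{lem:chart}
Each frame at a flat vertex extends to exactly one chart.
\end{lem}

\begin{proof}
It is enough to find one chart at a flat vertex $v$. Composing with $G$ then
gives all $48$ frames, and uniqueness has just been shown.

Let $w$ be a vertex within $6R$ of $v$. Each cell at $w$ is within $K\beta$ of
a regular one, by Lemma~\ref{lem:expand}, and these cells are linked through
triangular faces. So there is an isometry $\phi_w$ with $\phi_w(0)=w$ which
carries the minimal vectors to within $K\beta$ of the neighbors of $w$. We are
free to compose $\phi_w$ with any element of $G$.

Let $w'$ be the neighbor of $w$ near $\phi_w(b)$, and suppose that it is also
within $6R$ of $v$. Choose a tetrahedral cell of $L$ containing $0$ and $b$.
Its vertices correspond to $w'$ and three mutually adjacent neighbors of $w'$.
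The group $G$ is transitive on ordered triples of mutually adjacent minimal
vectors. So we can choose $\phi_{w'}$ such that $\phi_{w'}(x)$ and
$\phi_w(b+x)$ agree within $K\beta$ at the four vertices of a regular
tetrahedron containing $0$. Both maps are affine, so
\begin{equation}\label{eq:step}
|\phi_{w'}(x)-\phi_w(b+x)|\le K\beta(1+|x|)\qquad(x\in\mathbb R^3).
\end{equation}

By \eqref{eq:decomp}, each $z\in L\cap B_{2R}$ is a sum of at most $2R$ minimal
vectors. Starting from $\phi_v$, follow this path in $\Lambda$, choosing each
isometry from the previous one as above. The path stays within $6R$ of $v$. Let
$y(z)$ be its last vertex. Adding the inequalities \eqref{eq:step}, with $x$
the part of $z$ not yet traveled, we get
\[
|y(z)-\phi_v(z)|\le K\beta R^2\le\nu.
\]
So $y$ is a chart.
\end{proof}

Let $\cY$ be the set of charts, taken modulo periods. For $z\in L\cap B_R$,
define
\[
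A(z)=\sum_{y\in\cY}\bigl(|y(z)-y(0)|^2-|z|^2\bigr).
\]
This function is invariant under $G$. We claim that for $a,d\in L\cap B_R$,
\begin{equation}\label{eq:shift}
\sum_{y\in\cY}\bigl(|y(a+d)-y(a)|^2-|d|^2\bigr)=A(d)+O(M).
\end{equation}

Indeed, the restriction of $y(a+\cdot)$ to $U$ is a frame at the cubic vertex
$y(a)$. By the uniqueness principle, different charts give different frames. So
$y(a)$ is flat for all but at most $48M$ charts $y$. When $y(a)$ is flat, the
frame extends to a chart, which agrees with $y(a+\cdot)$ on $L\cap B_R$. This
matches the terms of the two sums in \eqref{eq:shift}, apart from at most $48M$
on each side. Every term is $O(\nu R)=O(1)$, and the claim follows.

\subsubsection{Comparison with edges}
In any quadrilateral in space, the squares of the diagonals add up to at most
the sum of the squares of the sides. Equality holds for parallelograms. We
iterate this inequality, in the manner of Enflo \cite{En}.

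Let $a,d\in L$ be orthogonal, with $|a+d|\le R$, and suppose that some element
of $G$ carries $a+d$ to $d-a$. Apply the inequality to the points $y(0)$,
$y(a)$, $y(a+d)$, $y(d)$, and sum over $\cY$. By \eqref{eq:shift},
\[
A(a+d)+A(d-a)\le2A(a)+2A(d)+KM,
\]
and therefore
\begin{equation}\label{eq:rect}
A(a+d)\le A(a)+A(d)+KM.
\end{equation}

Let $b$ be a minimal vector, and let $m$ be an integer with $|mb|\le R$. The
Cauchy--Schwarz inequality along the segment from $0$ to $mb$, together with
\eqref{eq:shift}, gives
\begin{equation}\label{eq:line}
A(mb)\le m^2\bigl(A(b)+KM\bigr).
\end{equation}

Now take $z\in Z$ and use \eqref{eq:decomp}. The first two terms are
orthogonal, and their sum and difference are $\sqrt2(z_1,z_2,0)$ and
$\sqrt2(z_2,z_1,0)$. The last two are orthogonal, and their sum and difference
are $\sqrt2(0,0,z_3)$ and $\sqrt2(0,z_3,0)$. The two sums are again orthogonal,
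and their sum and difference are $\sqrt2(z_1,z_2,\pm z_3)$. So we may apply
\eqref{eq:rect} three times and \eqref{eq:line} four times. This gives
\[
A(z)\le\frac{R^2}4A(b)+KR^2M.
\]

At a flat vertex, each of the twelve edges is the image of $\{0,b\}$ under four
charts. These edges are sound, and all but $12M$ sound edges have two flat
ends. Since $\sum_{e\ \mathrm{sound}}x_e=T+O(|\cD|)$, we find
\[
A(b)=8\sum_{e\ \mathrm{sound}}(4x_e+x_e^2)+O(M)=32T+8\xi+O(M).
\]
Therefore
\begin{equation}\label{eq:A}
A(z)\le R^2\,(8T+2\xi+KM)\qquad(z\in Z).
\end{equation}

\subsubsection{The energy of the shell}
Let $y$ be a chart at $v$. The points $y(z)$ with $0<|z|\le R$ are distinct,
and $|y(z)-v|$ is within $2\nu$ of $|z|$. Every smaller shell has radius at most
$R-2/R$, and $2/R>4\nu$. So when these points are listed by distance from $v$,
those with $z\in Z$ occupy the positions $J_R$. Including the other points of
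$\Lambda$ can only decrease the $j$th distance, and $f$ is decreasing. Hence
\[
\sum_{j\in J_R}f(\rho_j(v))\ge\sum_{z\in Z}f(|y(z)-v|).
\]

By convexity, for $r\ge1$,
\[
f(r)\ge f(R)-F(R)(r-R)\ge f(R)-F(R)\,\frac{r^2-R^2}{2R}.
\]
Average over the $48$ charts at $v$, and sum over the flat vertices. Using
\eqref{eq:A} and $f(R)\le RF(R)$, we obtain
\begin{align*}
\frac12\sum_{v\ \mathrm{flat}}\sum_{j\in J_R}f(\rho_j(v))
&\ge\frac{n_R}2(N-M)f(R)-\frac{F(R)}{192R}\sum_{z\in Z}A(z)\\
&\ge\frac{n_R}2Nf(R)-\frac{n_RRF(R)}{24}\,T-Kn_RRF(R)\,(M+\xi).
\end{align*}
The remaining terms of $W_R$ are positive. Since $n_R\le KR^3$, the first
statement of (c) follows from \eqref{eq:M}.

\subsubsection{The cost of the hcp pattern}
Finally let $R=\sqrt{12}$, and let $w\in\cH$. In the close packing which
approximates $\lambda\Lambda$ near $w$, the layers above and below $w$ are
mirror images. Let $u$ be a neighbor of $w$ in the layer above. In that close
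packing, $u$ has eighteen points within $\sqrt8$, and its mirror image is at
distance $\sqrt{32/3}<3.27$. So $\rho_{19}(u)\le3.3$ in $\Lambda$.

The vertex $u$ is not flat, because $w$ is not cubic. So the term
$f(\rho_{19}(u))$ of $W_{\sqrt{12}}$ has not yet been used. It is at least
$f(3.3)\ge F(3.4)/10$. Each $u$ arises from at most $K$ vertices $w$, so these
terms contribute at least $cF(3.4)|\cH|$. This completes the proof of
Lemma~\ref{lem:shells}.\qed

\begin{thebibliography}{99}

\bibitem{Bl} G. Blind, \emph{\"Uber Unterdeckungen der Ebene durch Kreise},
J. Reine Angew. Math. 236 (1969), 145--173.

\bibitem{BHS} S. V. Borodachov, D. P. Hardin and E. B. Saff,
\emph{Asymptotics of best-packing on rectifiable sets},
Proc. Amer. Math. Soc. 135 (2007), 2369--2380.

\bibitem{CKMRV} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and
M. Viazovska, \emph{Universal optimality of the $E_8$ and Leech lattices and
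interpolation formulas}, Ann. of Math. 196 (2022), 983--1082.

\bibitem{CR} D. Cooper and I. Rivin, \emph{Combinatorial scalar curvature and
rigidity of ball packings}, Math. Res. Lett. 3 (1996), 51--60.

\bibitem{De} M. Dehn, \emph{\"Uber die Starrheit konvexer Polyeder},
Math. Ann. 77 (1916), 466--473.

\bibitem{En} P. Enflo, \emph{On the nonexistence of uniform homeomorphisms
between $L_p$-spaces}, Ark. Mat. 8 (1969), 103--105.

\bibitem{GFT} G. Fejes T\'oth, \emph{Covering the plane by convex discs},
Acta Math. Acad. Sci. Hungar. 23 (1972), 263--270.

\bibitem{Fe} S. P. Ferguson, \emph{Sphere packings, V}, arXiv:math/9811077;
Discrete Comput. Geom. 36 (2006), 167--204.

\bibitem{FH} S. P. Ferguson and T. C. Hales, \emph{A formulation of the Kepler
conjecture}, arXiv:math/9811072; Discrete Comput. Geom. 36 (2006), 21--69.

\bibitem{FT} L. Flatley and F. Theil, \emph{Face-centered cubic
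crystallization of atomistic configurations},
Arch. Ration. Mech. Anal. 218 (2015), 363--416.

\bibitem{Ha98} T. C. Hales, \emph{The Kepler conjecture}, arXiv:math/9811078.

\bibitem{Ha05} T. C. Hales, \emph{A proof of the Kepler conjecture},
Ann. of Math. 162 (2005), 1065--1185.

\bibitem{DSP} T. C. Hales, \emph{Dense Sphere Packings: A Blueprint for Formal
Proofs}, Cambridge University Press, 2012.

\bibitem{Rev} T. C. Hales, J. Harrison, S. McLaughlin, T. Nipkow, S. Obua and
R. Zumkeller, \emph{A revision of the proof of the Kepler conjecture},
Discrete Comput. Geom. 44 (2010), 1--34.

\bibitem{Fly} T. C. Hales et al., \emph{A formal proof of the Kepler
conjecture}, Forum Math. Pi 5 (2017), e2.

\bibitem{HS} D. P. Hardin and E. B. Saff, \emph{Minimal Riesz energy point
configurations for rectifiable $d$-dimensional manifolds},
Adv. Math. 193 (2005), 174--204.

\bibitem{He} Q. He, \emph{Unified criteria for crystallization in hard-core
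lattice systems with applications to polyomino fluids and multi-component
mixtures}, arXiv:2602.05294.

\bibitem{MSS} A. Mazel, I. Stuhl and Y. Suhov, \emph{Kepler's conjecture and
phase transitions in the high-density hard-core model on $\mathbb Z^3$},
arXiv:2112.14250.

\bibitem{OAI} OpenAI, \emph{Universal optimality of the triangular lattice},
preprint, 2026, github.com/openai/math.

\bibitem{Qiu} Z. Qiu, X. Cheng, H. Hao and J. Liu, \emph{Body-centred cubic and
face-centred cubic lattices as minimizers of the three-dimensional Epstein zeta
function}, arXiv:2612.01679.

\bibitem{Ry} S. S. Ryshkov, \emph{On the question of final $\zeta$-optimality
of lattices providing the closest lattice packing of $n$-dimensional spheres},
Siberian Math. J. 14 (1973), 743--750.

\bibitem{Su} A. S\"ut\H o, \emph{Crystalline ground states for classical
particles}, Phys. Rev. Lett. 95 (2005), 265501.

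\bibitem{Th} F. Theil, \emph{A proof of crystallization in two dimensions},
Comm. Math. Phys. 262 (2006), 209--236.

\end{thebibliography}

\end{document}
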